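\documentclass[reqno, 11pt]{amsart}
\usepackage[letterpaper,hmargin=1in,vmargin=1in]{geometry}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[hidelinks]{hyperref}
\newtheorem{lem}{Lemma}
\newtheorem{thm}{Theorem}
\DeclareMathOperator \re {Re}
\DeclareMathOperator \Pf {Pf}
\DeclareMathOperator \tr {tr}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\numberwithin{equation}{section}
\numberwithin{lem}{section}

\title{Convergent short distance expansions for the massive Ising model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We show that the short distance expansion of the $n$-spin correlation in the massive scaling limit of the planar Ising model converges at all distances, for every $n$. For odd $n$ the correlation is $m^{1/8}$ times an entire function of the mass $m$. For even $n$ both phases are described by one series in the monomials $m^p(\log|m|)^j$ with $p\ge j^2$. In the ordered phase, the operator product expansion of any number of spins converges as soon as a circle about the expansion point separates them from the remaining spins, and its structure functions are entire in $m$. This establishes, for products of spins in this model, the analyticity hypothesis on which conformal perturbation theory rests.
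\end{abstract}
\maketitle

\section{Introduction}

We prove convergence of the short distance expansions of the massive Ising model on $\C$. For distinct points $a=(a_1,\dots,a_n)$ and real $m\neq0$, let
\[
G_m(a)=\langle\sigma(a_1)\cdots\sigma(a_n)\rangle_m
\]
be the near-critical scaling limit of the spin correlation in zero magnetic field \cite{pt81,cim,park}. Here $m>0$ is the ordered phase, with plus boundary conditions, and $m<0$ is the disordered phase. We choose units in which the fermion has mass $2|m|$, and $\langle\sigma\rangle_m=m^{1/8}$ for $m>0$. Since
\begin{equation}\label{e:scale}
G_m(ra)=r^{-n/8}G_{rm}(a),\qquad r>0,
\end{equation}
an expansion at $m=0$ is an expansion at short distance. Its form is decided by the parity of $n$.

\subsection{Short distance expansions}

\begin{thm}\label{t:short} Fix distinct points $a_1,\dots,a_n\in\C$.
\begin{enumerate}
\item If $n$ is odd, there is an entire function $E$, with $E(0)>0$, such that
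\[
G_m(a)=m^{1/8}E(m)\qquad\text{for all } m>0.
\]
\item If $n\ge2$ is even, there are entire functions $E_0,E_1,\dots$, with $E_1(0)<0<E_0(0)$, such that
\begin{equation}\label{e:even}
G_m(a)=\sum_{j=0}^\infty m^{j^2}(\log|m|)^jE_j(m)\qquad\text{for all real } m\ne0 .
\end{equation}
The series $\sum_j m^{j^2}t^jE_j(m)$ converges locally uniformly for $(m,t)\in\C^2$.
\end{enumerate}
\end{thm}

Thus an odd number of spins produces no logarithm at any order, while an even number always produces one at first order. In the even case, the disordered phase is obtained from the ordered one by changing the sign of $m$ and keeping $\log|m|$ fixed.

\subsection{Operator product expansions}

The local fields $\cO_I$ which occur in a product of $n$ spins are built by applying finitely many fermion modes to the identity when $n$ is even, and to $\sigma$ when $n$ is odd. The index $I$ is the set of modes applied, and the sum $\ell(I)$ of their levels is the dimension they add. The correlations of the $\cO_I$ are given by Wick's formula, which we write out in \eqref{e:odef}. They do not involve $a$.

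\begin{thm}\label{t:ope}
Fix distinct points $a_1,\dots,a_n\in\C$. There are entire functions $m\mapsto C_I(m;a)$ such that, for all $m>0$, all $p\ge0$, and all distinct $b_1,\dots,b_p$ with $\min|b_l|>\max|a_j|$,
\begin{equation}\label{e:ope}
G_m(a,b)=\sum_I C_I(m;a)\,\langle\cO_I(0)\,\sigma(b_1)\cdots\sigma(b_p)\rangle_m .
\end{equation}
The series converges absolutely. Its terms are $O(\vartheta^{\ell(I)})$ for every $\vartheta>\max|a_j|/\min|b_l|$, and for every $\vartheta>0$ if $p=0$.
\end{thm}

\noindent\textbf{Remarks.} 1. When $p=0$ the expectations in \eqref{e:ope} are explicit; see \eqref{e:F}. They carry all the fractional powers and logarithms in Theorem~\ref{t:short}.

\noindent 2. Up to one common constant, the Taylor coefficients of the $C_I$ can be computed recursively from the massless problem, using the Neumann series for the operator \eqref{e:A}.

\noindent 3. We treat the disordered phase only for $p=0$, and we do not consider a magnetic field.

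\subsection{Background and context}

Conformal perturbation theory, as formulated by Zamolodchikov \cite{zam}, rests on the hypothesis that the structure functions of a perturbed conformal field theory are analytic in the coupling, so that all non-analytic dependence sits in vacuum expectation values. Their Taylor coefficients have been studied order by order, for instance in \cite{mz,gm}. Convergence of operator product expansions is understood in conformal theories \cite{prer} and at each fixed order of perturbative $\varphi^4$ theory \cite{hk}. Neither setting involves summing a series in the coupling.

For two Ising spins much is known, because the correlation is expressed by a Painlev\'e~III transcendent. The first terms of \eqref{e:even} are due to Wu, McCoy, Tracy and Barouch \cite{wmtb}, and the leading constant was computed by Tracy \cite{tracy}. Complete series for Painlev\'e~III tau functions were proposed in \cite{gil} and, for generic monodromy, established in \cite{ilt,gl}. The Ising solution is a resonant limit of these, and we claim no novelty for Theorem~\ref{t:short} when $n=2$.

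For general $n$, Sato, Miwa and Jimbo \cite{smj} expressed $d_a\log G_m$ through branched solutions of the Dirac equation; see \cite{pt83,park}. Palmer \cite{palmer} found the limit of $d_a\log G_m$ as $m\downarrow0$, which gives the leading order. Recently Park, Virtanen and Webb \cite{pvw} proved that correlations in a bounded domain are analytic in the mass near the real axis. In the plane this fails at $m=0$. As far as we know, no expansion to all orders, even an asymptotic one, had been proved there for $n\ge3$.

We use several earlier ideas. The Clifford algebra formalism comes from \cite{smj}, and Ward identities for descendants of the spin field appear in \cite{fz}. A boundary value problem on a disc, with conditions on Bessel modes, is used in \cite{palmer}, and our uniqueness argument at $m=0$ is a variant of one in \cite{chi}. From Christiansen, Datchev and Yang \cite{cdy} we take the method of gauging away the branch points and comparing, by Fredholm theory, with the one-pole model of the same total flux. They showed that the Aharonov--Bohm resolvent has logarithms at zero energy for integer total flux and none for half-odd total flux. In our problem each spin carries flux $1/2$. Fredholm theory gives only meromorphic dependence on $m$, and we remove the poles by an argument in the spirit of Miwa's theorem on tau functions \cite{miwa}.

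\subsection{Plan of the paper}
Section~\ref{s:pre} collects facts about the Dirac equation, the results on $G_m$ that we quote, and the Ward identities. Section~\ref{s:in} solves a boundary value problem on a disc for complex mass. Theorem~\ref{t:short} is proved in Section~\ref{s:short} and Theorem~\ref{t:ope} in Section~\ref{s:ope}.

\subsection*{List of Notation}
\begin{itemize}
\item $\Delta=\frac14\lfloor n/2\rfloor$.
\item $o$ is the empty configuration if $n$ is even, and the single point $0$ if $n$ is odd. Thus $G_m(o)=m^{n/8-\Delta}$ for $m>0$.
\item $\lambda(m)=-\frac2\pi(\log|m|+\gamma)$ if $n$ is even, and $\lambda(m)=1$ if $n$ is odd. Here $\gamma$ is Euler's constant. The constant $m\lambda'(m)$ is denoted $\dot\lambda$.
\item $x_\alpha$, $x^\alpha$ and $d^\alpha$ are the regular, singular and decaying modes, and $k_\alpha$ is their level.
\item $M$ is a constant which may change from line to line.
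\end{itemize}

\section{Preliminaries}\label{s:pre}

\subsection{Modes of the Dirac equation}
For $m\in\C$, a \emph{solution} is a pair $u=(u_1,u_2)$ satisfying
\begin{equation}\label{e:dirac}
\mathcal Du=mu,\qquad \mathcal Du:=(\partial u_2,\bar\partial u_1).
\end{equation}
On an annulus we consider the \emph{odd} case, where solutions change sign around the centre, and the \emph{even} case, where they are single-valued. For two solutions of the same type the integrand in
\[
Q(u,v)=\frac1{2i}\oint u_1v_1\,dz+u_2v_2\,d\bar z
\]
is closed. Hence $Q$ does not depend on the (counterclockwise) circle, and $\partial$, $\bar\partial$ are antisymmetric for $Q$.

The modes are indexed by $k\in\Z$ in the odd case and by $k\in\frac12+\Z$ in the even case. Put
\[
\phi_\tau=z^\tau\sum_{q\ge0}\frac{(m^2z\bar z)^q}{q!\,\Gamma(\tau+q+1)},\qquad \kappa=K_0(2m|z|)+(\log m+\gamma)I_0(2m|z|).
\]
Both are entire in $m^2$, and $\partial\phi_\tau=\phi_{\tau-1}$, $\bar\partial\phi_\tau=m^2\phi_{\tau+1}$. Define
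\[
e_k=(\phi_{k-1/2},\,m\phi_{k+1/2})\quad(k\in\Z\text{ or }k>0),\qquad
e_{-k}=-\tfrac2\pi\partial^{k-1/2}(\partial\kappa,\,m\kappa)\quad(k=\tfrac12,\tfrac32,\dots).
\]
Let $e_k^*$ be obtained from $e_k$ by exchanging the two components and exchanging $z$ with $\bar z$. These are solutions, entire in $m$. In the odd case
\begin{equation}\label{e:shift}
\partial e_k=e_{k-1},\quad \partial e_k^*=m^2e^*_{k+1},\quad \bar\partial e^*_k=e^*_{k-1},\quad\bar\partial e_k=m^2e_{k+1},
\end{equation}
and we write $\xi=e_0-e_0^*$ and $\eta=e_0+e_0^*$.

For $m>0$ the solutions $\xi$ and $-\frac2\pi(\partial K_0(2m|z|),mK_0(2m|z|))$ decay exponentially. Differentiating them, and applying $*$, gives the exponentially decaying solutions
\begin{equation}\label{e:dk}
d_k=e_{-k}-\lambda m^{2k}e_k^*,\qquad d_k^*=e^*_{-k}-\lambda m^{2k}e_k,\qquad k>0,
\end{equation}
where $\lambda=1$ in the odd case and $\lambda=-\frac2\pi(\log m+\gamma)$ in the even case.

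With $\epsilon_k=(-1)^{\lfloor|k|\rfloor}$ we have
\begin{equation}\label{e:pair}
Q(e_k,e_l)=-Q(e_k^*,e_l^*)=\epsilon_k\delta_{k+l,0},\qquad Q(e_k,e_l^*)=0 .
\end{equation}
Indeed, angular integration leaves only $l=-k$ in the first formula and $l=k$ in the second. In the odd case take the constant term in the radius. In the even case, shrinking the circle gives $Q(e_{1/2},e_{-1/2})=1$ and $Q(e_k,e_k^*)=0$ for $k>0$. The rest follows from the antisymmetry of $\partial$ and from $Q(d_k,d_k^*)=0$, which holds for $m>0$ by decay.

The \emph{regular modes} $x_\alpha$ are $e_k$ and $e_k^*$ with $k>0$, together with $\eta$ in the odd case. The \emph{level} $k_\alpha$ is $k$, or $0$ for $\eta$. The corresponding \emph{singular modes} $x^\alpha$ are $\epsilon_ke_{-k}$, $-\epsilon_ke^*_{-k}$, $\xi/2$, and the \emph{decaying modes} $d^\alpha$ are $\epsilon_kd_k$, $-\epsilon_kd_k^*$, $\xi/2$. Thus
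\[
Q(x_\alpha,x^\beta)=\delta_{\alpha\beta},\qquad Q(x_\alpha,x_\beta)=Q(x^\alpha,x^\beta)=0 .
\]
The series for the Bessel functions give, as $k\to+\infty$, locally uniformly in $m\in\C$ and $z\ne0$,
\begin{equation}\label{e:large}
e_k=\frac{z^{k-1/2}}{\Gamma(k+\frac12)}\big((1,0)+O(k^{-1})\big),\qquad
\epsilon_ke_{-k}=\frac{\Gamma(k+\frac12)}{\pi z^{k+1/2}}\big((1,0)+O(k^{-1})\big).
\end{equation}
At $m=0$ these formulas hold for all $k>0$ without error terms. So, on the circle $|z|=r$, the mode $x_\alpha$ has size $w_\alpha(r):=r^{k_\alpha}/\Gamma(k_\alpha+\frac12)$, and $x^\alpha$ and $d^\alpha$ have size $1/w_\alpha(r)$.

By separation of variables, a solution in an annulus has the expansion
\[
u=\sum_\alpha Q(u,x^\alpha)\,x_\alpha+Q(u,x_\alpha)\,x^\alpha .
\]
On each circle inside the annulus its terms decay exponentially in $k_\alpha$, as one sees by computing the two coefficients on a larger and a smaller circle. A solution is \emph{regular} at a point if its expansion there has no singular modes. For $m>0$ the $x_\alpha$ grow exponentially, so a solution which is $L^2$ near infinity is a sum of decaying modes.

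\subsection{Spin correlations}\label{s:facts}
Let $m>0$. Besides \eqref{e:scale}, we use the following facts from \cite[Theorem~1, Definition~4, Proposition~7, and the end of Section~1.2]{park}. They go back to \cite{smj,pt81,pt83}.

The function $G_m(a)$ is smooth and positive, and
\begin{equation}\label{e:cluster}
G_m(a,z)\to m^{1/8}G_m(a)\qquad\text{as } z\to\infty .
\end{equation}
For each $j$ there is a unique solution $W_j\in L^2(\C)$, changing sign around each of $a_1,\dots,a_n$, whose expansion at $a_l$ is $\delta_{jl}\xi+T_{jl}\eta$ plus regular modes of positive level. With $Q_j$ denoting the pairing around $a_j$,
\begin{equation}\label{e:smj}
\partial_{a_j}\log G_m=-\tfrac12Q_j(W_j,e_{-1}),\qquad \bar\partial_{a_j}\log G_m=-\tfrac12Q_j(W_j,e^*_{-1}).
\end{equation}
For even $n$ the matrix $T$ is antisymmetric and
\begin{equation}\label{e:kw}
G_{-m}(a)=|\Pf T|\,G_m(a).
\end{equation}
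This is positive, by Griffiths' inequality and the case $n=2$.

To compare notation: the mass in \cite{park} is $-m$, and in terms of the spinors $f_j$ and coefficients $\mathcal A_{j,j}$, $\mathcal B_{l,j}$ defined there, $W_j=\pi^{-1/2}(f_j,-\overline{f_j})$, $Q_j(W_j,e_{-1})=-\frac12\mathcal A_{j,j}$, and $T_{jl}=i\mathcal B_{l,j}$ for $l\neq j$.

\subsection{Ward identities}\label{s:ward}
Fix $\rho$ with $\max|a_j|<\rho<\min|b_l|$. On the circle $|z|=\rho$ we use the modes of the same parity as $n$. We consider two problems.

In the \emph{inner problem}, $m\in\C$ and the branch points are the $a_j$. The space $\cS$ consists of solutions near $\{|z|\le\rho\}$ which change sign around each branch point and have finitely many singular modes there. The \emph{data modes} are the singular modes at the branch points and the regular modes on the circle. We put $\bQ=\sum_jQ_j-Q_\circ$, where $Q_\circ$ is the pairing on the circle.

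In the \emph{outer problem}, $m>0$ and the branch points are the $b_l$. The space $\cS$ is defined likewise near $\{|z|\ge\rho\}$, and its elements must be $L^2$ near infinity. The data modes are the singular modes at the branch points and the singular modes on the circle. We put $\bQ=\sum_lQ_l+Q_\circ$.

In both problems we identify $u\in\cS$ with its expansions at the branch points and on the circle. By Stokes' theorem, $\bQ$ vanishes on $\cS\times\cS$.

Enumerate the data modes as $y_\mu$. Let $\omega_\mu$ be $w_\alpha(\rho)$ or $1/w_\alpha(\rho)$ if $y_\mu$ is the circle mode $x_\alpha$ or $x^\alpha$, and $1$ if it is a point mode. For a finite set $I$, let $y_I$ be the ordered wedge product of the $y_\mu$ with $\mu\in I$, let $\omega_I$ be the product of the $\omega_\mu$, and let $\ell(I)$ be the sum of the levels of the circle modes in $I$. If the point modes are taken from a fixed finite set, then
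\begin{equation}\label{e:count}
|I|\le M\big(1+\ell(I)^{1/2}\big),\qquad \sum_Ie^{-\delta\ell(I)}<\infty\quad\text{for all }\delta>0.
\end{equation}
Let $\cF$ be the space of series $f=\sum f_Iy_I$ which involve finitely many point modes and satisfy $|f_I|\omega_I\le Me^{-\delta\ell(I)}$ for some $M,\delta>0$. By \eqref{e:count} it is an algebra. A mode, or an element of $\cS$, acts on $\cF$ by
\[
\hat uf=(\text{data part of }u)\wedge f+\iota_uf,
\]
where $\iota_u$ is the antiderivation with $\iota_uy_\mu=\bQ(u,y_\mu)$. Then $\hat u\hat v+\hat v\hat u=\bQ(u,v)$.

We call the problem \emph{solvable} if for each $\mu$ there is $u_\mu\in\cS$ with data part $y_\mu$, and if for some $\delta>0$ the numbers $g_{\mu\nu}:=-\bQ(u_\mu,y_\nu)$ satisfy
\begin{equation}\label{e:gbd}
|g_{\mu\nu}|\le M\omega_\mu\omega_\nu e^{-\delta\ell(\{\mu,\nu\})}
\end{equation}
whenever the point modes are taken from a fixed finite set. The identity $\bQ(u_\mu,u_\nu)=0$ says that $g$ is antisymmetric. Define $P(y_I)=\Pf(g_{\mu\nu})_{\mu,\nu\in I}$, with $P(1)=1$ and $P(y_I)=0$ for odd $|I|$. A Pfaffian has at most $|I|^{|I|/2}$ terms, so \eqref{e:count} and \eqref{e:gbd} give
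\begin{equation}\label{e:pbd}
|P(y_I)|\le M\omega_Ie^{-\delta'\ell(I)}\qquad\text{for every }\delta'<\delta .
\end{equation}
Hence $P$ extends to $\cF$, and all the series below converge absolutely.

\begin{lem}\label{l:ward}
For a solvable problem, $P(\hat uf)=0$ for all $u\in\cS$ and $f\in\cF$. A linear functional $\Phi$ on the span of the $y_I$ such that $\Phi(\hat u_\mu y_I)=0$ for all $\mu$ and $I$ equals $\Phi(1)P$.
\end{lem}
\begin{proof}
Let $u\in\cS$ have data part $\sum c_\mu y_\mu$. Then $\bQ(u,u_\nu)=0$ reads
\begin{equation}\label{e:graph}
\bQ(u,y_\nu)=-\sum_\mu c_\mu g_{\mu\nu}.
\end{equation}
In particular $u$ is determined by its data part. Given \eqref{e:graph}, the identity $P(\hat uy_I)=0$ is the expansion of the Pfaffians $P(y_\mu\wedge y_I)$ along the first row. For the second claim, note that $\hat u_\mu y_I$ is $y_\mu\wedge y_I$ plus finitely many terms of lower degree, and use induction on the degree.
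\end{proof}

\begin{lem}\label{l:flow}
Suppose a solvable problem depends on a parameter, and let $\nabla$ be a derivative in the parameter, acting on expansions coefficient by coefficient. Suppose $X$ is a linear map on expansions with $\nabla u_\mu+Xu_\mu\in\cS$ for all $\mu$, and $\hat X$ is an operator on $\cF$ with $[\hat X,\hat u]=\widehat{Xu}$. Then, on the span of the $y_I$,
\[
\nabla P=P\hat X-P(\hat X1)\,P .
\]
\end{lem}
\begin{proof}
Differentiating the finite sum $P(\hat u_\mu y_I)=0$ and using Lemma~\ref{l:ward} twice gives
\[
(\nabla P)(\hat u_\mu y_I)=-P(\widehat{\nabla u_\mu}\,y_I)=P(\widehat{Xu_\mu}\,y_I)=P(\hat X\hat u_\mu y_I).
\]
Now apply the second part of Lemma~\ref{l:ward} to $\Phi=\nabla P-P\hat X$.
\end{proof}

Using the modes at a branch point $z_0$, define
\[
L=-\sum_{k\ge0}(-1)^k\big(\hat e_{-k-1}\hat e_k+m^2\hat e^*_{-k}\hat e^*_{k+1}\big),\qquad
\bar L=\sum_{k\ge0}(-1)^k\big(\hat e^*_{-k-1}\hat e^*_k+m^2\hat e_{-k}\hat e_{k+1}\big).
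\]
Only finitely many terms act nontrivially on a given $f\in\cF$. By \eqref{e:shift} and \eqref{e:pair}, $[L,\hat u]=-\widehat{\partial u}$ and $[\bar L,\hat u]=-\widehat{\bar\partial u}$ for modes $u$ at $z_0$. If $\Omega\in\cF$ involves only circle modes, then
\begin{equation}\label{e:L1}
L\Omega=\tfrac12\,\xi\wedge e_{-1}\wedge\Omega,\qquad\bar L\Omega=\tfrac12\,\xi\wedge e^*_{-1}\wedge\Omega .
\end{equation}

\begin{lem}\label{l:smj}
Let $m>0$. Let $\mathsf c$ consist of the branch points of a solvable problem and possibly some points on the other side of the circle. Suppose the spinor $W$ which Section~\ref{s:facts} attaches to $\mathsf c$ and $z_0$ restricts to an element of $\cS$. If $\Omega\in\cF$ involves only circle modes and is annihilated by the circle part of $\hat W$, then
\[
P(L\Omega)=P(\Omega)\,\partial_{z_0}\log G_m(\mathsf c),\qquad P(\bar L\Omega)=P(\Omega)\,\bar\partial_{z_0}\log G_m(\mathsf c).
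\]
\end{lem}
\begin{proof}
We have $\hat W(e_{-1}\wedge\Omega)=\xi\wedge e_{-1}\wedge\Omega+Q_{z_0}(W,e_{-1})\,\Omega$, and likewise for $e_{-1}^*$. Apply $P$, and use Lemma~\ref{l:ward}, \eqref{e:L1} and \eqref{e:smj}.
\end{proof}

\section{The inner problem for complex mass}\label{s:in}

\subsection{A Fredholm operator}
Choose $R$ with $\max|a_j|<R<\rho$, and let $\D=\{|z|<R\}$. Put $Y=\prod_j(z-a_j)^{1/2}$, and let $Y_j$ be the value of $Y(z-a_j)^{-1/2}$ at $a_j$. We write
\[
u=(f/Y,\ \tilde f/\bar Y),\qquad (f,\tilde f)\in\mathcal X:=H^{3/2}(\D)^2 .
\]
This removes the branching, since $f$, $\tilde f$ and $Y/\bar Y=\prod_j(z-a_j)/|z-a_j|$ are single-valued. Define
\begin{equation}\label{e:A}
\cA(m)u=\bigg(\bar\partial f-m\frac Y{\bar Y}\tilde f,\ \ \partial\tilde f-m\frac{\bar Y}Yf,\ \ \Big(\frac{f(a_j)}{Y_j}-\frac{\tilde f(a_j)}{\bar Y_j}\Big)_j,\ \ \big(w_\alpha(R)\,Q_R(u,x^\alpha)\big)_\alpha\bigg),
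\end{equation}
where $Q_R$ is the integral defining $Q$, taken over $|z|=R$. The target is $\mathcal Y=H^{1/2}(\D)^2\oplus\C^n\oplus\mathfrak h$, where $\mathfrak h$ consists of sequences with $\sum(1+k_\alpha)^2|c_\alpha|^2<\infty$.

The first two entries vanish exactly when $u$ is a solution. If $u$ is a solution near $a_j$, then, since $f$ and $\tilde f$ are continuous, shrinking the circle gives $Q_j(u,e_k)=Q_j(u,e_k^*)=0$ for $k>0$, and
\[
Q_j(u,\eta)=\sqrt\pi\,\big(f(a_j)/Y_j-\tilde f(a_j)/\bar Y_j\big).
\]
So the third entry vanishes exactly when $u$ is regular at every $a_j$.

\begin{lem}\label{l:fred}
The family $\cA(m)\colon\mathcal X\to\mathcal Y$ is entire, $\cA(m)-\cA(0)$ is compact, and $\cA(0)$ is invertible.
\end{lem}
\begin{proof}
Multiplication by $(Y/\bar Y)^{\pm1}$ maps $H^{3/2}(\D)$ to $W^{1,3/2}(\D)$, which embeds compactly in $H^{1/2}(\D)$. The trace of $u$ lies in $H^1(\partial\D)$. Each term of the last entry involves one Fourier coefficient of $u_1$ and one of $u_2$, with multipliers which are entire in $m$ and, by \eqref{e:large}, differ by $O(k_\alpha^{-1})$ from their values at $m=0$. This proves the first two claims.

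Now let $m=0$ and $s=\lceil n/2\rceil$. Write $Y=z^{n/2}Y_0$, where $Y_0^{\pm1}$ are power series in $1/z$ converging on $|z|\ge R$. The terms of the last entry with $x_\alpha=e_k$ record the Fourier coefficients of $f/Y_0$ of frequency at least $s$. These are related to the same coefficients of $f$ by an invertible triangular Toeplitz operator. The map sending $f$ to $\bar\partial f$ and these coefficients is therefore onto, and its kernel consists of the polynomials of degree less than $s$. The same holds for $\tilde f$, with polynomials in $\bar z$. There remain $2s$ scalar entries: one for each $a_j$ and, if $n$ is odd, one for $x_\alpha=\eta$. Hence $\cA(0)$ has index zero.

For a polynomial $q$ of degree less than $s$, define $c(q)\in\C^{2s}$ as follows. Let $c_j(q)=q(a_j)/Y_j$ for $j\le n$, and, if $n$ is odd, let $c_{n+1}(q)$ be $i$ times the coefficient of $z^{s-1}$. The map $c$ is injective, and the residue theorem for $q^2/Y^2$ gives $\sum_jc_j(q)^2=0$. So its range $\cL$ is an isotropic subspace of dimension $s$, and
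\begin{equation}\label{e:split}
\C^{2s}=\cL\oplus\overline\cL
\end{equation}
is a Hermitian orthogonal decomposition. An element of the kernel of $\cA(0)$ has the form $(q/Y,\overline{q'/Y})$, and the $2s$ scalar conditions say that $c(q)=\overline{c(q')}$. By \eqref{e:split}, $q=q'=0$.
\end{proof}

\subsection{Meromorphic continuation}
By the analytic Fredholm theorem \cite[Theorem~C.8]{dz}, $\cA(m)^{-1}$ is meromorphic on $\C$, and its polar parts have finite rank. Let $\Sigma$ be its set of poles. It does not contain $0$.

\begin{lem}\label{l:mero}
For $m\notin\Sigma$ the inner problem is solvable, with any $\delta<\log(\rho/R)$ and with locally uniform constants. The functions $m\mapsto P(y_I)$ are meromorphic on $\C$. At each point of $\Sigma$ the orders of their poles are bounded independently of $I$.
\end{lem}
\begin{proof}
For a circle mode $y_\mu=x_\alpha$, let $v_\mu\in\mathcal Y$ have $w_\alpha(R)$ in position $\alpha$ of the last entry and zeros elsewhere. Put $u_\mu=\cA(m)^{-1}v_\mu$. For a point mode, let $\chi$ be a smooth cutoff to a small neighbourhood of the point. Put $u_\mu=\chi y_\mu+\cA(m)^{-1}v_\mu$, where the first two entries of $v_\mu$ cancel the smooth error produced by $\chi$ and the others are zero.

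In both cases $u_\mu$ has data part $y_\mu$. Its expansion in $\max|a_j|<|z|<R$ contains at most one regular mode, so by \eqref{e:large} it extends $u_\mu$ to all $|z|\ge R$. Thus $u_\mu\in\cS$, and
\[
g_{\mu\nu}=\mathsf q_\nu(m)\,\cA(m)^{-1}v_\mu(m),\qquad \mathsf q_\nu:=-\bQ(\,\cdot\,,y_\nu),
\]
where $\mathsf q_\nu$ is computed on $|z|=R$ or on a small circle about the branch point. The vectors $v_\mu$ and the functionals $\mathsf q_\nu$ are entire in $m$. For the circle mode $x_\alpha$ their norms are at most $M(1+k_\alpha)w_\alpha(R)$. Since $w_\alpha(R)=(R/\rho)^{k_\alpha}w_\alpha(\rho)$, this proves \eqref{e:gbd}.

Near $m_0\in\Sigma$, write $\cA(m)^{-1}$ as a holomorphic family plus a family whose rank and order of pole are at most $r$. The matrix $(g_{\mu\nu})_{\mu,\nu\in I}$ splits in the same way. Expand its determinant multilinearly in the rows. Terms with more than $r$ rows from the second summand vanish. Hence $P(y_I)^2$ has a pole of order at most $r^2$.
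\end{proof}

By \eqref{e:graph}, the meromorphic functions $g_{\mu\nu}$ do not depend on the choice of $R$ and $\rho$.

\subsection{Zero mass}
We write $P_m$ when we need to display the mass, and $L_j$, $\bar L_j$, $\xi_j$ for $L$, $\bar L$, $\xi$ at $a_j$.

\begin{lem}\label{l:zero}
We have $\sum_jP_0(a_jL_j1+\bar a_j\bar L_j1)=-\Delta$. If $n$ is even, then also
\[
|P_0(\xi_1\wedge\dots\wedge\xi_n)|=2^{n/2},\qquad \theta:=P_0(e^*_{1/2}\wedge e_{1/2})>0,
\]
where the last two modes are circle modes.
\end{lem}
\begin{proof}
Let $\Pi$ be the projection on $\cL$ in \eqref{e:split}. Since $\Pi+\overline\Pi=1$ and $\Pi$ is Hermitian, its diagonal entries equal $\frac12$. For $j\le2s$ let $q_j$ be the polynomial such that $c(q_j)$ is the $j$th column of $2\Pi$; thus $c_j(q_j)=1$. For $j\le n$, the solution with data $\xi_j$ is $\pi^{-1/2}(q_j/Y,-\overline{q_j/Y})$. Its coefficient $A_j$ of $e_1$ at $a_j$ is given by
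\[
2A_j=\frac{q_j'(a_j)}{Y_j}-\frac12\sum_{l\ne j}\frac1{a_j-a_l}.
\]
By \eqref{e:L1} and \eqref{e:pair}, $P_0(L_j1)=A_j/2$ and $P_0(\bar L_j1)=\overline{A_j}/2$. Next,
\[
2\sum_{j\le n}a_jA_j=\sum_{j\le n}c_j(zq_j')-\frac{n(n-1)}4,\qquad \sum_{j\le2s}c_j(zq_j')=2\tr\Big(z\frac d{dz}\Big)=s(s-1),
\]
where the trace is over polynomials of degree less than $s$. For odd $n$ the term $j=n+1$ of the last sum is $s-1$. So $2\sum a_jA_j$ equals $-n/4$ for even $n$ and $-(n-1)/4$ for odd $n$. This proves the first claim.

Let $n$ be even. The coefficient of $\eta$ at $a_l$ in the solution with data $\xi_j$ is $(2\Pi-1)_{lj}$. Thus the matrix of $g$ on $\xi_1,\dots,\xi_n$ is the transpose of $-2(2\Pi-1)$. Since $(2\Pi-1)^2=1$, its Pfaffian has modulus $2^{n/2}$.

Finally, let $u$ be the solution with data $e_{1/2}+e_{1/2}^*$. By uniqueness $u_2=\overline{u_1}$. So $u_1\sim t_j(z-a_j)^{-1/2}$ at $a_j$ with $t_j$ real. Since $g$ is antisymmetric, $u_1=1+\theta/(\pi z)+O(z^{-2})$ at infinity. The residue theorem for $u_1^2$ gives $2\theta/\pi=\sum t_j^2$. If all $t_j$ were zero, then $u_1^2$ would be entire, vanish at $a_1$, and tend to $1$ at infinity, which is impossible.
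\end{proof}

\section{Short distance expansions}\label{s:short}

In this section $P$ and $\cF$ refer to the inner problem, and $\lambda(m)$ is the value of $\lambda$ in \eqref{e:dk} for the modes on the circle.

\subsection{Removing the poles}
Using circle modes, define
\[
B=B_m=\sum_{k>0}\epsilon_km^{2k}\,e_k^*\wedge e_k .
\]
Because of the Gamma function in $w_\alpha$, both $B$ and $e^{\lambda B}$ lie in $\cF$ for all complex $m$ and $\lambda$. We also write $B$ for multiplication by $B$. By \eqref{e:pair}, for circle modes with $k>0$,
\begin{equation}\label{e:B}
[B,\hat e_{-k}]=-m^{2k}\hat e_k^*,\qquad [B,\hat e^*_{-k}]=-m^{2k}\hat e_k .
\end{equation}

The scaling operator $\mathsf S=m\partial_m-z\partial-\bar z\bar\partial-\frac12$ maps families of solutions to families of solutions. On the modes at $a_j$ it acts by
\[
\mathsf Se_k=(-k-a_j\partial-\bar a_j\bar\partial)e_k,
\]
and likewise on $e_k^*$. On the circle $\mathsf Se_k=-ke_k$ for $k\ge0$. For $k>0$ we have $\mathsf Sd_k=kd_k$, so \eqref{e:dk} gives
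\[
\mathsf Se_{-k}=ke_{-k}+\dot\lambda m^{2k}e_k^*,
\]
first for $m>0$ and then for all $m$. The same formulas hold with starred and unstarred modes exchanged.

Let $X$ be this action on the modes. Then $\mathsf Su_\mu\in\cS$ has the expansion $m\partial_mu_\mu+Xu_\mu$. Let $N$ multiply $y_I$ by $\ell(I)$, and let $N_j$ multiply $y_I$ by the sum of the levels of its modes at $a_j$. By \eqref{e:B}, Lemma~\ref{l:flow} applies with
\[
\hat X=\hat X_m=\sum_j(N_j+a_jL_j+\bar a_j\bar L_j)-N-\dot\lambda B .
\]
It gives
\begin{equation}\label{e:flow}
m\partial_mP=P\hat X-hP,\qquad h(m):=P(\hat X1).
\end{equation}
By Lemma~\ref{l:zero}, $h(0)=-\Delta$. The next lemma is the main step of the paper.

\begin{lem}\label{l:entire}
There is an entire function $C$, with $C(0)=1$ and $mC'=(h+\Delta)C$, such that $\Psi:=CP$ has the following properties. Each $\Psi(y_I)$ is entire in $m$, the bound \eqref{e:pbd} holds for $\Psi$ locally uniformly in $m\in\C$, and
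\begin{equation}\label{e:psiflow}
m\partial_m\Psi=\Psi(\hat X+\Delta).
\end{equation}
\end{lem}
\begin{proof}
Let $m_0\in\Sigma$. By Lemma~\ref{l:mero}, the orders of the poles of the $P(y_I)$ at $m_0$ have a maximum $r\ge0$. Choose $I$ for which $(m-m_0)^rP(y_I)$ is nonzero at $m_0$. The function $(m-m_0)^rP(\hat Xy_I)$ is a series of holomorphic functions. It converges uniformly on a small circle about $m_0$, by \eqref{e:pbd}, and hence inside the circle. Therefore \eqref{e:flow} gives
\[
\frac{h(m)}m=\frac{P(\hat Xy_I)}{mP(y_I)}-\frac{\partial_mP(y_I)}{P(y_I)}=\frac r{m-m_0}+\text{holomorphic}.
\]
Thus $(h+\Delta)/m$ is meromorphic on $\C$ and regular at $0$, and its poles are simple with positive integer residues. It follows that
\[
C(m)=\exp\int_0^m\frac{h(t)+\Delta}t\,dt
\]
is entire and vanishes to order $r$ at $m_0$. So $C$ cancels the poles of all the $P(y_I)$. The bound extends across $\Sigma$ by the maximum principle, and \eqref{e:psiflow} follows from \eqref{e:flow}.
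\end{proof}

By Lemma~\ref{l:entire}, the function
\begin{equation}\label{e:F}
F(m,\lambda):=\Psi(e^{\lambda B})=\sum_K\lambda^{|K|}\,m^{2\sum_{k\in K}k}\ \Psi\Big(\bigwedge_{k\in K}\epsilon_k\,e_k^*\wedge e_k\Big)
\end{equation}
is entire on $\C^2$. Here $K$ runs over finite sets of positive indices. Since $2\sum_{k\in K}k\ge|K|^2$, its Taylor series contains only monomials $m^p\lambda^j$ with $p\ge j^2$. In particular $F(m,\lambda(m))\to C(0)$ as $m\to0$.

\subsection{The ordered phase}

\begin{lem}\label{l:low}
After multiplying $C$ by a positive constant, we have
\[
G_m(a)=G_m(o)\,F(m,\lambda(m))\qquad\text{for all }m>0 .
\]
\end{lem}
\begin{proof}
Let $\Omega=e^{\lambda(m)B}$. By \eqref{e:B} and \eqref{e:dk}, $\hat d_k\Omega=\hat d_k^*\Omega=0$. In the odd case the circle mode $\xi$ also annihilates $\Omega$, because $\Omega$ does not contain $\eta$. On the circle $W_j$ is a sum of decaying modes, so Lemma~\ref{l:smj} applies with $\mathsf c=a$ when $m\notin\Sigma$.

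We have $m\partial_m\Omega=(N+\dot\lambda B)\Omega$ and $N_j\Omega=0$. Hence \eqref{e:psiflow}, Lemma~\ref{l:smj} and \eqref{e:scale} give
\[
m\frac d{dm}\big[\Psi(\Omega)\big]=\Delta\Psi(\Omega)+\sum_j\Psi(a_jL_j\Omega+\bar a_j\bar L_j\Omega)=\Big(\Delta-\frac n8+m\partial_m\log G_m(a)\Big)\Psi(\Omega).
\]
By continuity the two ends agree for all $m>0$. So $\Psi(\Omega)$ is a constant multiple of $G_m(a)/G_m(o)$. Since $\Psi(\Omega)\to1$ as $m\downarrow0$ and $G_m>0$, the constant is positive.
\end{proof}

We keep this normalization of $C$, $\Psi$ and $F$ from now on.

\subsection{The disordered phase}

\begin{lem}\label{l:high}
If $n$ is even, then $G_{-m}(a)=F(-m,\lambda(m))$ for all $m>0$.
\end{lem}
\begin{proof}
The map $(u_1,u_2)\mapsto(u_1,-u_2)$ sends solutions of mass $-m$ to solutions of mass $m$. On expansions it acts by $Je_k=e_k$, $Je_k^*=-e_k^*$. Thus $J$ preserves $\bQ$ and exchanges $\xi$ with $\eta$ at each $a_j$. Put $\Xi=\xi_1\wedge\dots\wedge\xi_n$, and define $U\colon\cF\to\cF$ by
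\[
U(y_{\mu_1}\wedge\dots\wedge y_{\mu_r})=\widehat{Jy_{\mu_1}}\cdots\widehat{Jy_{\mu_r}}\,\Xi .
\]
If $u$ is a mode with zero data part, then $\widehat{Ju}\,\Xi=0$. Therefore $U\hat u=\widehat{Ju}\,U$ for all $u$, and Lemma~\ref{l:ward} gives
\[
\Psi_mU=\Psi_m(\Xi)\,P_{-m}\qquad\text{if }\pm m\notin\Sigma .
\]

The operators $L_j$, $\bar L_j$ are even in $m$ and in the starred modes, while $B$ is odd in both because $2k$ is odd. The operators $N$ and $N_j$ commute with $U$. Hence $B_mU=UB_{-m}$ and $\hat X_mU=U\hat X_{-m}$. Now \eqref{e:psiflow} shows that
\[
m\partial_m\Psi_m(\Xi)=\Psi_mU\big((\hat X_{-m}+\Delta)1\big)=(h(-m)+\Delta)\Psi_m(\Xi).
\]
The function $C(-m)$ solves the same equation. So $\Psi_mU=P_0(\Xi)\Psi_{-m}$. Applying this to $e^{\lambda B_{-m}}$ gives
\begin{equation}\label{e:dual}
\Psi_m(\Xi\wedge e^{\lambda B_m})=P_0(\Xi)\,F(-m,\lambda).
\end{equation}

Let $m>0$, $m\notin\Sigma$, and $\Omega=e^{\lambda(m)B_m}$. The circle part of each $\hat W_j$ annihilates $\Omega$, and $Q_l(W_j,\xi)=2T_{jl}$. By induction on the number of factors $\xi_j$, the Ward identities for $W_1,\dots,W_n$ give
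\[
\Psi_m(\Xi\wedge\Omega)=\Pf(-2T)\,\Psi_m(\Omega).
\]
Combining this with \eqref{e:dual}, \eqref{e:kw}, and Lemmas~\ref{l:zero} and~\ref{l:low}, we obtain $G_{-m}(a)=|F(-m,\lambda(m))|$. By continuity this holds for all $m>0$.

The functions $m^p\lambda(m)^j$ with $p\ge j^2$ form an asymptotic scale as $m\downarrow0$, and $F(m,\lambda(m))$ is real for $m>0$. So the Taylor coefficients of $F$ are real. Thus $F(-m,\lambda(m))$ is real, never vanishes, and tends to $C(0)>0$ as $m\downarrow0$. It is therefore positive.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:short}]
For odd $n$ take $E(m)=F(m,1)$. For even $n$, expand the entire function $F(m,-\frac2\pi(t+\gamma))$ in powers of $t$. The coefficient of $t^j$ is entire and divisible by $m^{j^2}$, and we call the quotient $E_j$. Lemmas~\ref{l:low} and~\ref{l:high} give \eqref{e:even}. Finally, \eqref{e:F} shows that $E_0(0)=C(0)>0$ and $E_1(0)=-\frac2\pi\theta C(0)$, which is negative by Lemma~\ref{l:zero}.
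\end{proof}

\subsection{Example}
Let $n=2$ and $a=(r/2,-r/2)$. At $m=0$ the solution with data $e_{1/2}^*$ is $(r/(2Y),\,\bar z/\bar Y)$. Hence $\theta=\pi r/2$, and
\[
G_m(a)=E_0(0)\big(1-rm\log|m|+O(m)\big).
\]
In terms of $t=2|m|r$ this is the correction $\mp\frac t2\log t$ found in \cite{wmtb}, with the upper sign in the ordered phase.

\section{Operator product expansions}\label{s:ope}

Throughout this section $m>0$, and primes mark the objects attached to the outer problem.

\subsection{The outer problem}
If $p=0$, the outer problem is solved by the decaying modes $d^\alpha$. We denote the resulting matrix by $g^\emptyset$. By \eqref{e:dk}, its only nonzero entries are $\epsilon_k\lambda(m)m^{2k}$ in position $(e_k,e_k^*)$, and their negatives in the transposed positions. Thus, in the inner space $\cF$,
\begin{equation}\label{e:vac}
\sum_I\Pf(-g^\emptyset_{\alpha\beta})_{\alpha,\beta\in I}\ x_I=e^{\lambda(m)B}.
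\end{equation}

\begin{lem}\label{l:out}
Let $p\ge1$ and $\rho<r<r'<\min|b_l|$. The outer problem is solvable with $\delta=\log(r/\rho)$, with constants locally uniform in $(m,b)$, and the $u'_\mu$ depend smoothly on $(m,b)$. For circle modes,
\begin{equation}\label{e:far}
|g'_{\alpha\beta}-g^\emptyset_{\alpha\beta}|\le\frac M{\min|b_l|-r'}\cdot\frac1{w_\alpha(r)w_\beta(r)},
\end{equation}
with $M$ independent of $b$.
\end{lem}
\begin{proof}
We use the identity $\re(\bar v\cdot\mathcal Dv)=\re\bar\partial(v_1\bar v_2)$ twice. First, if $v$ is a decaying solution outside a circle, then Stokes' theorem gives
\begin{equation}\label{e:ext}
m\|v\|^2_{L^2(|z|>r)}\le\|v\|^2_{L^2(|z|=r)} .
\end{equation}
Second, suppose $v\in L^2(\C)$ is smooth away from finitely many branch points, and is a solution near them and near infinity. If it is regular at each branch point, with coefficient $t_l$ of $\eta$, then
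\begin{equation}\label{e:energy}
\re\int\bar v\cdot(m-\mathcal D)v=m\|v\|^2_{L^2}+\sum_l|t_l|^2 .
\end{equation}

Form the operator \eqref{e:A} for the branch points $(o,b)$ on a large disc, using $d^\alpha$ in place of $x^\alpha$ in the last entry. By \eqref{e:dk} and \eqref{e:large} this is a compact change, so the index is still zero. A solution near the boundary whose last entry vanishes is a sum of decaying modes, and by \eqref{e:ext} it extends to an $L^2$ solution outside the disc. By \eqref{e:energy} the operator is injective, and hence invertible. Consequently, for every smooth $\psi$ with compact support away from the branch points, there is a unique regular $v\in L^2$ with $(m-\mathcal D)v=\psi$, and it satisfies $m\|v\|_{L^2}\le\|\psi\|_{L^2}$.

For a point mode put $u'_\mu=\chi y_\mu+v$, as in Lemma~\ref{l:mero}. For a circle mode put $u'_\alpha=\chi d^\alpha+v$. Here $\chi$ equals $1$ on $|z|\le r'$, is supported in $|z|<\min|b_l|$, and has $|\nabla\chi|\le2/(\min|b_l|-r')$. In both cases $v$ is the regular solution which cancels the error made by $\chi$. It is regular at $0$, so it contributes nothing to the data on the circle. In the second case \eqref{e:ext} gives
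\[
\|v\|_{L^2}\le\frac M{(\min|b_l|-r')\,w_\alpha(r)} .
\]
By interior elliptic estimates, $|Q_\circ(v,x^\beta)|\le M\|v\|_{L^2}/w_\beta(r)$. This proves \eqref{e:far}. It also proves \eqref{e:gbd}, since $m^{2k_\alpha}w_\alpha(r)^2$ is bounded.

To move the $b_l$, pull back by diffeomorphisms which translate small neighbourhoods of the $b_l$ and are the identity outside slightly larger ones. This changes the invertible operator above by a first order differential operator, supported away from the branch points and the boundary, whose coefficients are smooth and depend smoothly on $b$. The inverse therefore depends smoothly on $(m,b)$.
\end{proof}

The numbers $-g'_{\alpha\beta}$ are the coefficients of the regular modes in the solution with singular part $x^\alpha$ at the origin. In other words, they are the modes of the fermion propagator in the presence of the spins at $(o,b)$. For a finite set $I$ of regular modes with $|I|$ even, the field $\cO_I$ is defined by Wick's formula
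\begin{equation}\label{e:odef}
\langle\cO_I(0)\,\sigma(b_1)\cdots\sigma(b_p)\rangle_m:=G_m(o,b)\,\Pf(-g'_{\alpha\beta})_{\alpha,\beta\in I}.
\end{equation}
Thus $\cO_\emptyset$ is $1$ or $\sigma$. For even $n$ the $\cO_I$ are normal ordered products of derivatives of the fermion, and for odd $n$ they are the descendants considered in \cite{fz}.

\subsection{Proof of Theorem \ref{t:ope}}
Define
\[
C_I(m;a)=\Psi(x_I).
\]
These functions are entire by Lemma~\ref{l:entire}. We apply \eqref{e:pbd} to both problems and let $R\downarrow\max|a_j|$ and $r\uparrow\min|b_l|$, where $r$ is arbitrary if $p=0$. This gives the stated bound on the terms of \eqref{e:ope}, locally uniformly in $m>0$. For $p=0$, the identity \eqref{e:ope} is Lemma~\ref{l:low} together with \eqref{e:vac}.

Let $p\ge1$. Both sides of \eqref{e:ope} are continuous in $m$, so we may assume $m\notin\Sigma$. Using the inner matrix $g$ on the circle modes, define
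\[
\Omega'=\sum_I\Pf(-g_{\alpha\beta})_{\alpha,\beta\in I}\ x^I\in\cF',\qquad
Z(b)=P'(\Omega')=\sum_IP(x_I)\,\Pf(-g'_{\alpha\beta})_{\alpha,\beta\in I},
\]
where $x^I$ is the ordered wedge product of the $x^\alpha$ with $\alpha\in I$. We must show that
\begin{equation}\label{e:goal}
G_m(a,b)=C(m)\,G_m(o,b)\,Z(b).
\end{equation}

The derivative $\partial_{b_l}u'_\mu$ belongs to $\cS'$. Its expansion is obtained by differentiating the coefficients and adding the action of $-\partial$ on the modes at $b_l$. So Lemma~\ref{l:flow} applies with $\hat X=L_l$, the operator $L$ at $b_l$. Since $\Omega'$ does not depend on $b$,
\begin{equation}\label{e:dZ}
\partial_{b_l}Z=P'(L_l\Omega')-P'(L_l1)\,Z .
\end{equation}
Termwise differentiation is justified by \eqref{e:L1} and \eqref{e:pbd}.

We evaluate both terms with Lemma~\ref{l:smj}. The spinor attached to $b_l$ and the configuration $(o,b)$ has only regular modes on the circle, and these annihilate $1$. Hence
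\[
P'(L_l1)=\partial_{b_l}\log G_m(o,b).
\]
The spinor attached to $b_l$ and the configuration $(a,b)$ restricts to an element of the inner space $\cS$ which is regular at every $a_j$. By \eqref{e:graph}, on the circle it is a sum of multiples of $x_\alpha+\sum_\beta g_{\alpha\beta}x^\beta$. Each of these annihilates $\Omega'$, because $\Omega'=\exp(-\frac12\sum g_{\alpha\beta}\,x^\alpha\wedge x^\beta)$. Hence
\[
P'(L_l\Omega')=Z\,\partial_{b_l}\log G_m(a,b).
\]

Insert these in \eqref{e:dZ}, and argue in the same way for $\bar\partial_{b_l}$. We find that $Z(b)G_m(o,b)/G_m(a,b)$ is constant on the connected set of configurations $b$ in $\{|z|>\rho\}$.

To find the constant, let $b_1,\dots,b_p$ tend to infinity, each sufficiently fast compared with the previous one. By \eqref{e:cluster}, the ratio $G_m(o,b)/G_m(a,b)$ tends to $G_m(o)/G_m(a)$. By \eqref{e:far}, \eqref{e:vac} and dominated convergence, $Z(b)$ tends to $P(e^{\lambda(m)B})$. By Lemma~\ref{l:low}, the product of these two limits is $1/C(m)$. This proves \eqref{e:goal}. \qed

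\end{document}
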